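\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ALG}{\mathsf{ALG}}

\title{Lower Bounds Beyond $n\log n$ for Submodular Function Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every deterministic algorithm for submodular function minimization (SFM) on $n$ elements makes $\Omega(n\log^2 n/\log\log n)$ queries to an evaluation oracle. The best previous bound was $\Omega(n\log n)$ [Chakrabarty et al., FOCS 2022]. We also prove that every bounded-error randomized algorithm makes $\Omega(n\log n\cdot\log\log n/\log\log\log n)$ queries. To our knowledge this is the first super-linear lower bound for randomized SFM, and it answers a question from the same paper. Both bounds come from one family of functions. Its new feature is that an element which the algorithm has paid to identify can be hidden again, so that the algorithm pays for the same element many times.
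\end{abstract}

\section{Introduction}

A function $f:2^V\to\R$ on the subsets of an $n$-element set $V$ is \emph{submodular} if the gain $f(S\cup\{u\})-f(S)$ from a new element $u$ never increases as $S$ grows. Cut functions, matroid rank functions and entropies are standard examples. In submodular function minimization (SFM), an algorithm must find a set minimizing $f$, and it can access $f$ only by asking an \emph{evaluation oracle} for values $f(S)$. We study how many queries this takes as a function of $n$ alone. The oracle returns exact real numbers, and computation between queries is free.

Polynomially many queries suffice \cite{GLS88,S00,IFF01}. After a long sequence of improvements, Jiang \cite{J21} brought the number down to $O(n^2\log n)$, and Ene and Nguyen \cite{EN26} recently achieved this bound in polynomial time.

Lower bounds have moved much more slowly. For deterministic algorithms, Harvey \cite{H08} proved a bound of $n$, and Graur, Pollner, Ramaswamy and Weinberg \cite{GPRW20} raised it to $2n$. Chakrabarty, Graur, Jiang and Sidford \cite{CGJS22} then proved a bound of $\Omega(n\log n)$, which is still reported as the best known in \cite{EN26}. Their argument does not apply to randomized algorithms. For those, we know of no bound better than the $\Omega(n)$ that follows from \cite{CLSW17}, and \cite{CGJS22} asks for a super-linear one.

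\subsection{Our Results}

We improve the lower bound in both models.

\begin{theorem}[Lower bound for deterministic algorithms]\label{thm:det}
If a deterministic algorithm minimizes every submodular function on $n$ elements with at most $q$ evaluation queries, then
\[
q=\Omega\!\left(\frac{n\log^2 n}{\log\log n}\right).
\]
\end{theorem}

\begin{theorem}[Lower bound for randomized algorithms]\label{thm:rand}
If a randomized algorithm makes at most $q$ evaluation queries and minimizes every submodular function on $n$ elements with probability at least $2/3$, then
\[
q=\Omega\!\left(n\log n\cdot\frac{\log\log n}{\log\log\log n}\right).
\]
\end{theorem}

In particular, SFM cannot be solved with $O(n\log n)$ queries, even with randomization. The proofs are self-contained.

\subsection{Our Techniques}

\noindent\textbf{Recap of the Previous Construction.}
The function of \cite{CGJS22} is built from a hidden list of pairs of elements. A query sees past a pair only if it contains the first element of the pair and omits the second. An adversary who repeatedly halves a set of candidates can make each pair cost a deterministic algorithm about $\log n$ queries. Once found, however, an element is known to be inside or outside the minimizer, and it is of no further use to the adversary. The whole instance is described by $O(n\log n)$ bits, and the lower bound is of the same order.

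\medskip\noindent\textbf{Ideas Behind our Construction.}
We keep the hidden list, whose elements we call \emph{keys}, and the halving adversary. We change what the algorithm gains by finding the keys. On a block $W$ of $w$ elements we hide about $w/K$ ``in-keys'' $R$ and equally many ``out-keys'' $L$, where $K$ is a parameter. Let $B$ be the rest of $W$. Finding all keys tells the algorithm only that a minimizer $S$ satisfies one of
\[
S\subseteq R,\qquad R\subseteq S\subseteq R\cup B,\qquad R\cup B\subseteq S .
\]
The order of the keys has no further meaning. We can therefore place fresh instances on all three of $R$, $B$ and $L$, sacrificing only two elements. An element that serves as a key moves to a block about $K$ times smaller, so a typical element serves about $\log n/\log K$ times. If each key costs $\Omega(K)$ queries, the total is
\[
\Omega\!\left(nK\cdot\frac{\log n}{\log K}\right).
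\]
We achieve this with $K\approx\log n$ for deterministic algorithms and with $K\approx\log\log n$ for randomized ones.

\medskip\noindent\textbf{Obtaining Submodularity.}
Outside the three ranges above, our function is a decision list: the first key that a query violates selects an affine function. As in \cite{CGJS22}, the scale of these functions drops steeply along the list. There, a violated pair gives all later elements the same marginal, which is what hides them. We cannot do this, because the function must be essentially flat on the subsets of $R$. When an in-key is violated, we give large positive marginals to the elements \emph{outside} $R$ and small negative marginals to the elements of $R$. Out-keys are treated symmetrically.

\medskip\noindent\textbf{Query Complexity Lower Bounds.}
With uniform coefficients, these affine functions would reveal $|S\cap R|$ or $|S\cap L|$. We prevent this by giving each element a random coefficient at its own scale. After Gaussian elimination against earlier queries, the uncertainty in one new coefficient masks everything at smaller scales. A query then amounts to learning the first violated key and inspecting at most two non-keys. Since only a small fraction of $W$ consists of keys, a small constant times $w$ such inspections are of little help.

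What remains is a variant of the \textsc{HiddenPermutation} (or \textsc{LeadingOnes}) game. Afshani, Agrawal, Doerr, Doerr, Larsen and Mehlhorn \cite{AAD+19} proved that this game, on $n$ positions, has deterministic complexity $\Theta(n\log n)$ and randomized complexity $\Theta(n\log\log n)$. The $\log\log$ phenomenon that we exploit is their discovery. Our variant has non-keys and an extra type of move, so we prove the bound we need directly, using a coding argument in place of their potential function.

\medskip\noindent\textbf{Limitations and Open Questions.}
Our results fall short of the most desirable statement, a lower bound matching the $O(n^2\log n)$ upper bound. We neither prove nor refute a bound of $n^{1+c}$ for a constant $c>0$. Re-using keys in our way gains at most a logarithmic factor, since blocks shrink geometrically. Like those of \cite{CGJS22}, our functions have an exponentially large range, so the theorems do not address integer-valued functions of polynomial range. It is also open whether Theorem~\ref{thm:det} holds for randomized algorithms.

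\subsection{Further Related Work}

\noindent\textbf{Other Regimes for SFM.}
For functions with values in $[-1,1]$, an $\varepsilon$-approximate minimizer can be found with $\tilde O(n/\varepsilon^2)$ queries \cite{ALS20}. Lower bounds on the number of parallel rounds appear in \cite{BS20,CCK21,CGJS22}. We do not improve those.

\medskip\noindent\textbf{Query Lower Bounds and Cuts.}
Cut functions are natural candidates for hard instances, but they have repeatedly admitted fast algorithms. Examples are global minimum cut in simple graphs \cite{RSW18,AEG+22} and directed reachability (see \cite{FMS26} and the references there). Perturbing an instance while preserving the answers to all queries made is the idea behind the cut dimension of \cite{GPRW20}. Our masking argument is related, but it uses perturbations to hide structure rather than to change the minimum.

\section{Preliminaries}

Logarithms are in base $2$, the ground set is $V=[n]$, and $n$ is always sufficiently large. We write $S+u$ and $S-u$ for adding and removing an element, $\ind_S$ for the indicator vector of $S$, and $\partial_u f(S):=f(S+u)-f(S)$ for the \emph{marginal} of $u\notin S$. A function $f$ on the subsets of $W$ is submodular if and only if
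\begin{equation}\label{eq:square}
\partial_j f(S)\ge\partial_j f(S+i)\qquad\text{for all $S\subseteq W$ and distinct $i,j\in W\setminus S$.}
\end{equation}
This inequality is symmetric in $i$ and $j$. If $f$ is submodular, then so is $S\mapsto f(W\setminus S)$.

\begin{definition}[Normalized functions]
A function $f:2^W\to\R$ is \emph{normalized} if it is submodular, $f(\emptyset)=f(W)=0$, and all its marginals lie in $[-1,1]$.
\end{definition}

\begin{definition}[Key lists]
A \emph{key list} on $W$ is a sequence $h_1,\dots,h_{2m}$ of distinct elements of $W$. A set $S$ \emph{violates} $h_t$ if $t$ is odd and $h_t\notin S$, or if $t$ is even and $h_t\in S$. We let $t(S)$ be the least index of a violated key, and $t(S)=\infty$ if there is none. The last two keys are called \emph{guards}.
\end{definition}

We count the output of an algorithm as one more query. To prove our theorems, we may assume that the algorithm makes at most $q+1\le n^2$ queries whatever answers it receives. A randomized algorithm is a distribution over such deterministic algorithms.

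\section{Our Construction}

Section~\ref{sec:block} shows how to combine three normalized functions into one. Section~\ref{sec:family} applies this step along a ternary tree.

\subsection{Main Building Block}\label{sec:block}

Fix $W\subseteq[n]$ and a key list $h_1,\dots,h_{2m}$ on $W$. Let $R$ and $L$ be the sets of keys with odd and even index, and let $B:=W\setminus(R\cup L)$. For $D\in\{R,L\}$, let $h_D$ be the guard in $D$ and put $D^\circ:=D-h_D$. We are given normalized functions $f_R$ on $R^\circ$, $f_B$ on $B$, and $f_L$ on $L^\circ$.

\medskip\noindent\textbf{Component I: The Guards.}
For $D\in\{R,L\}$ and $X\subseteq D$, define
\[
g_D(X):=\begin{cases}|X|&\text{if }h_D\notin X,\\ f_D(X-h_D)&\text{if }h_D\in X.\end{cases}
\]
Thus $f_D$ is visible only on sets that contain the guard.

\medskip\noindent\textbf{Component II: The Masks.}
Let $\Gamma:=n^{2n}$. For $t\in[2m]$ and $u\in[n]$, take a \emph{noise value} $\rho_{t,u}\in[1,2]$ and set
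\[
\sigma_{t,u}:=\Gamma^{(2m-t)n+(n+1-u)},\qquad a_{t,u}:=\rho_{t,u}\,\sigma_{t,u}.
\]
The scales $\sigma_{t,u}$ decrease by a factor $\Gamma$ at each step of the lexicographic order on $(t,u)$, and the smallest is $\Gamma$. Let $D_t:=R$ for odd $t$ and $D_t:=L$ for even $t$. For $X\subseteq W$, define
\[
P_t(X):=\begin{cases}
g_{D_t}(X)&\text{if }X\subseteq D_t,\\[2pt]
\sum_{u\in X\setminus D_t}a_{t,u}+n\,|D_t\setminus X|&\text{otherwise.}
\end{cases}
\]

\medskip\noindent\textbf{The main building block.}
Let $X_t(S):=S$ for odd $t$ and $X_t(S):=W\setminus S$ for even $t$, so that $S$ violates $h_t$ exactly when $h_t\notin X_t(S)$. Define
\begin{equation}\label{eq:block}
F(S):=\begin{cases}
P_t(X_t(S))&\text{if }t=t(S)<\infty,\\
f_B(S\cap B)&\text{if }t(S)=\infty.
\end{cases}
\end{equation}

\begin{lemma}[Properties of the main building block]\label{lem:block}
For every choice of noise values:
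\begin{enumerate}
\item $F(X)=g_R(X)$ for all $X\subseteq R$, and $F(W\setminus X)=g_L(X)$ for all $X\subseteq L$;
\item the function $F/(6n^2\Gamma^{2mn})$ is normalized.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:block}.

\subsection{The Function Family}\label{sec:family}

Let $K=K(n)\le\log n$ be an integer that tends to infinity with $n$.

\medskip\noindent\textbf{The tree.}
Each node $v$ has a size $w_v$, and the root has size $n$. A node of size $w<\sqrt n$ is a leaf. A node of size $w\ge\sqrt n$ has parameter $m:=\lceil w/K\rceil$, two \emph{outer} children of size $m-1$, and a \emph{middle} child of size $w-2m$. Note that
\begin{equation}\label{eq:sizes}
\frac{w}{2K}\le m-1\le\frac wK,\qquad w-2m\ge\Big(1-\frac3K\Big)w .
\end{equation}
Hence every leaf has size at least $\sqrt n/(2K)\ge2$. The tree depends only on $n$ and $K$.

\medskip\noindent\textbf{Recursive definition.}
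An instance assigns to each node $v$ a \emph{block} $W_v$ of $w_v$ elements, starting with $[n]$ at the root. At each internal node it specifies noise values and a key list of length $2m$ on $W_v$. The blocks of the children are then $R^\circ$, $B$ and $L^\circ$. The function of an internal node is obtained from those of its children by \eqref{eq:block}, divided by $6n^2\Gamma^{2mn}$.

In the \emph{unmarked} instance, all leaf functions are zero. In the instance \emph{marked at a leaf $\lambda$}, the function at $\lambda$ is instead $S\mapsto|S\cap\{u'\}|-|S\cap\{u\}|$, where $u<u'$ are the two smallest elements of $W_\lambda$. The input to the algorithm is the function at the root.

\medskip\noindent\textbf{The path of a query.}
Evaluating the function sends a set down the tree. Suppose $S\subseteq W_v$ arrives at an internal node $v$, and let $t=t(S)$.
\begin{itemize}
\item If $t=\infty$, the set $S\cap B$ \emph{passes} to the middle child.
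\item If $t<\infty$ and $h_{D_t}\in X_t(S)\subseteq D_t$, the set $X_t(S)-h_{D_t}$ \emph{passes} to the child with block $D_t^\circ$.
\item Otherwise the query \emph{stops} at $v$.
\end{itemize}
Every query either stops at exactly one internal node or reaches exactly one leaf.

\subsubsection{Properties of Our Construction}

Call a leaf \emph{deep} if its depth is at least
\[
\Delta:=\left\lfloor\frac{K\log n}{100\log K}\right\rfloor,
\]
where the root has depth $0$.

\begin{lemma}[Properties of the family]\label{lem:family}
Fix the key lists and noise values.
\begin{enumerate}
\item The unmarked instance and all marked instances are submodular.
\item The instance marked at $\lambda$ agrees with the unmarked instance on every set that does not reach $\lambda$, and each of its minimizers reaches $\lambda$.
\item The deep leaves have total size at least $0.9n$.
\end{enumerate}
\end{lemma}

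\begin{proof}
The leaf functions are normalized, so Part 1 follows from Lemma~\ref{lem:block} by induction.

A query that stops at an internal node has a nonnegative value that does not depend on the leaf functions. A query that reaches a leaf has, as its value, a positive multiple of the value at that leaf. Moreover, every value of a child's function occurs in its parent's function, up to a positive factor. For the outer children this is Part 1 of Lemma~\ref{lem:block}, and for the middle child we use the sets between $R$ and $R\cup B$. So the marked instance has a negative minimum, and Part 2 follows.

For Part 3, pick a uniformly random element and follow the blocks containing it until it becomes a guard or reaches a leaf. There are at most $2K\sqrt n$ leaves and fewer internal nodes, so it becomes a guard with probability $o(1)$. Consider the drop in the logarithm of the block size in one step. By \eqref{eq:sizes}, the element moves to an outer child with probability at most $2/K$, and then the drop is at most $\log(2K)$. A move to the middle child causes a drop of at most $5/K$. The expected drop per step is therefore at most $3\log K/K$, and the expected total drop in the first $\Delta$ steps is at most $0.03\log n$. Reaching a leaf requires a total drop of more than $\frac12\log n$. By Markov's inequality, this happens within $\Delta$ steps with probability at most $0.06$.
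\end{proof}

\section{Lower Bounds}

In Section~\ref{sec:sim} we reduce evaluation queries to moves in a combinatorial game, with one game for each internal node. We then bound the length of this game for deterministic players (Section~\ref{sec:det}) and for random key lists (Section~\ref{sec:rand}). Throughout, $\delta:=10^{-4}$.

\subsection{From Evaluation Queries to a Game}\label{sec:sim}

\begin{definition}[The key game]
A key list $h_1,\dots,h_{2m}$ on a known set $W$ is hidden from a player, who has two kinds of moves.
\begin{itemize}
\item A \emph{probe} of $S\subseteq W$ returns $t(S)$.
\item A \emph{test} of $u\in W$ returns $t$ if $u=h_t$, and $0$ if $u$ is not a key.
\end{itemize}
The game is \emph{won} when a probe returns $\infty$ or a test finds a guard. The list is then disclosed.
\end{definition}

\noindent\textbf{The simulator.}
We describe a simulator that answers queries to the unmarked instance without knowing the noise values. It accesses the key lists only through the games, and it never repeats a test. Once a game is won, it uses the disclosed list instead of making moves. It also has a supply of numbers $\xi_1,\dots,\xi_{n^2}\in[1+\eta,2-\eta]$, where $\eta:=n^{-3}$.

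For a node $v$ and an index $t$, define $c_t\in\R^{W_v}$ by $c_t(u):=a_{t,u}$ for $u\notin D_t$ and $c_t(u):=-n$ for $u\in D_t$. Then
\begin{equation}\label{eq:affine}
P_t(X)=nm+\langle c_t,\ind_X\rangle\qquad\text{whenever }X\not\subseteq D_t .
\end{equation}
For each pair $(v,t)$, the simulator stores an initially empty list of triples $(z^i,p_i,\gamma_i)$. Here $z^i$ is a vector, $p_i$ is an element called a \emph{pivot}, and $\gamma_i$ is the value that the simulator has claimed for $\langle c_t,z^i\rangle$. It maintains $z^i(p_i)\ne0$, and $z^i(p_j)=0$ for $j<i$.

When a set $S$ arrives at an internal node $v$, the simulator proceeds as follows.
\begin{enumerate}
\item Probe $S$ to obtain $t=t(S)$. If $t=\infty$, pass to the middle child. Otherwise put $X:=X_t(S)$.
\item Test the elements of $X$ in increasing order until one outside $D_t$ is found. If there is none, then $X\subseteq D_t$. In that case pass to the outer child if $X$ contains the guard $h_{D_t}$, and answer $|X|$ if it does not.
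\item Otherwise write $\ind_X=\sum_i\mu_iz^i+z$, where $z$ vanishes at all stored pivots. This decomposition is unique. Test the elements of the support of $z$ in increasing order until an element $p\notin D_t$ is found.
\begin{itemize}
\item If there is none, put $\gamma:=-n\sum_uz(u)$.
\item If $p$ is found, put $\gamma:=z(p)\,\sigma_{t,p}\,\xi$, where $\xi$ is the next unused number of the supply, and store $(z,p,\gamma)$.
\end{itemize}
Answer $nm+\sum_i\mu_i\gamma_i+\gamma$.
\end{enumerate}
A query that reaches a leaf is answered $0$. Every answer is divided by the normalizing constants along its path, which depend only on the tree.

\begin{lemma}[Masking]\label{lem:mask}
Fix all key lists and a deterministic algorithm that makes at most $n^2$ queries.
\begin{enumerate}
\item For every supply $\xi$, there are noise values for which the run on the unmarked instance is identical to the simulated run.
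\item Let the noise values be independent and uniform in $[1,2]$, and let the $\xi_i$ be independent and uniform in $[1+\eta,2-\eta]$. For every sequence $\mathbf S$ of queries,
\[
\Pr[\text{the run on the unmarked instance makes }\mathbf S]\ \ge\ 0.99\cdot\Pr[\text{the simulated run makes }\mathbf S].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\mathbf S$. Together with the key lists, it determines all vectors $z$ and pivots $p$ computed by the simulator. Let $k\le n^2$ be the total number of stored triples.

We first claim that every stored triple $(z,p,\gamma)$ satisfies $|z(u)/z(p)|\le n!$ for all $u$. The $r$ vectors stored earlier for the same $(v,t)$ span the same space as the indicator vectors $y^1,\dots,y^r$ that produced them. So $z$ is the unique vector in $\ind_X+\mathrm{span}(y^1,\dots,y^r)$ that vanishes at $p_1,\dots,p_r$. By the Schur complement formula, $z(u)=\det M_u/\det M$. Here $M=(y^i(p_j))_{i,j\le r}$, and $M_u$ is $M$ bordered by a row for $\ind_X$ and a column for $u$. Each $M_u$ is a $0/1$ matrix of order $r+1\le n$, and $\det M_p$ is a nonzero integer. The claim follows.

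By \eqref{eq:affine}, the real oracle gives the simulated answers provided that $\langle c_t,z\rangle=\gamma$ for every stored triple. (When no pivot is found, $z$ is supported on $D_t$ and this equation holds automatically.) Since $p$ is the smallest element of the support of $z$ outside $D_t$, the equation is equivalent to
\begin{equation}\label{eq:solve}
\rho_{t,p}=\xi-\sum_{u>p,\ u\notin D_t}\frac{z(u)}{z(p)}\,\Gamma^{p-u}\rho_{t,u}+\frac{n}{\sigma_{t,p}}\sum_{u\in D_t}\frac{z(u)}{z(p)} .
\end{equation}
Choose all non-pivot noise values arbitrarily in $[1,2]$. For each $(v,t)$, use \eqref{eq:solve} to define the pivot noise values in decreasing order of $p$. By induction, the right side differs from $\xi$ by at most $3n^2\,n!/\Gamma\le\eta$, so all these values lie in $[1,2]$. This proves Part 1.

For Part 2, let $\Xi\subseteq[1+\eta,2-\eta]^k$ be the set of $(\xi_1,\dots,\xi_k)$ for which the simulated run makes $\mathbf S$. That run has probability $\mathrm{vol}(\Xi)/(1-2\eta)^k$. Equation \eqref{eq:solve} maps a point of $\Xi$, together with the non-pivot noise values, to a full noise vector for which the real run makes $\mathbf S$. The map is affine, and in a suitable order of coordinates it is triangular with unit diagonal. So it preserves volume, and the real run makes $\mathbf S$ with probability at least $\mathrm{vol}(\Xi)$. Finally, $(1-2\eta)^{n^2}\ge0.99$.
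\end{proof}

\begin{lemma}[Charging queries to nodes]\label{lem:charge}
In a simulated run, no query passes from $v$ to a child before the game at $v$ is won. If that game is won after more than $\delta w_v$ moves, then at least $\delta w_v/4$ queries stop at $v$.
\end{lemma}

\begin{proof}
Passing to the middle child requires a probe that returns $\infty$. Passing to an outer child requires that all of $X$, including a guard, has been tested. Either event wins the game.

Each arrival at $v$ causes one probe and at most two tests that return $0$, because such a test ends the scan in Step 2 or Step 3. Over the whole run, at most $2m$ tests at $v$ find keys. So if the game is won during the $j$-th arrival, then $3j+2m>\delta w_v$. The preceding $j-1$ arrivals all stopped at $v$, and $j-1\ge\delta w_v/4$ because $m=o(w_v)$.
\end{proof}

\subsection{Lower Bound for Deterministic Algorithms}\label{sec:det}

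In this subsection, $K:=\lfloor\log n\rfloor$. The adversary in the next lemma is that of \cite{CGJS22} (see also \cite{AAD+19}), extended to handle tests.

\begin{lemma}\label{lem:detgame}
Let $\sqrt n\le w\le n$ and $m=\lceil w/K\rceil$. In the key game on $w$ elements, an adversary can answer the first $\lfloor\delta w\rfloor$ moves so that the game is not won and the answers are consistent with some key list.
\end{lemma}

We first use the lemma to prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Run the algorithm against the simulator, with $\xi_i=3/2$ for all $i$. At each internal node $v$, answer the first $\lfloor\delta w_v\rfloor$ moves as in Lemma~\ref{lem:detgame}, then fix a consistent list and answer truthfully. This is well defined: by Lemma~\ref{lem:charge}, a query arrives at $v$ only after the list of its parent, and hence $W_v$, has been fixed. When the algorithm halts, fix all remaining lists consistently, from the root down.

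By Lemma~\ref{lem:mask}, this is a real run on an unmarked instance. Suppose that no query, including the output, reaches some leaf $\lambda$. By Lemma~\ref{lem:family}, the algorithm behaves identically on the instance marked at $\lambda$, and there its output is wrong. So every leaf is reached, and every game is won. Lemmas~\ref{lem:charge} and~\ref{lem:family} now give
\[
q+1\ \ge\ \frac\delta4\sum_{v\text{ internal}}w_v\ \ge\ \frac\delta4\sum_{\lambda\text{ deep}}\Delta\,w_\lambda\ \ge\ \frac{0.9\,\delta}{4}\,n\Delta=\Omega\!\left(\frac{n\log^2n}{\log\log n}\right).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detgame}]
The adversary fixes the pairs $(h_{2i-1},h_{2i})$ in order. On starting pair $i$, it lets $U$ be the set of elements that are neither tested nor fixed as keys. Thus $|U|\ge w-\delta w-2m\ge w/2$. It answers as follows.
\begin{itemize}
\item A test of a fixed key, or a probe that violates a fixed key, is answered truthfully.
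\item Any other test returns $0$, and the tested element is removed from $U$.
\item For any other probe $S$: if $|U\cap S|\ge|U|/2$, return $2i$ and replace $U$ by $U\cap S$. Otherwise return $2i-1$ and replace $U$ by $U\setminus S$.
\end{itemize}
Any two distinct elements of $U$ are a consistent choice for pair $i$. As soon as $|U|<4$, the adversary fixes two of them and starts the next pair. This is possible because a move at most halves $|U|$.

Each fixed pair has absorbed more than $\log w-3$ moves. So at most $\delta w/(\log w-3)<m-1$ pairs get fixed, where we use $m\ge w/(2\log w)$. Hence no probe returns $\infty$ and no test finds a guard. To complete the list, take the current pair from $U$ and the later pairs from the remaining untested elements.
\end{proof}

\subsection{Lower Bound for Randomized Algorithms}\label{sec:rand}

In this subsection, $K:=\lfloor\log\log n\rfloor$.

\begin{lemma}\label{lem:randgame}
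Let $\sqrt n\le w\le n$ and $m=\lceil w/K\rceil$. Against a uniformly random key list on $w$ elements, every deterministic player wins the key game within $\delta w$ moves with probability at most $0.1$.
\end{lemma}

Again we derive the theorem first.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Choose the key lists uniformly at random from the root down, and choose the noise values independently and uniformly in $[1,2]$. Independently, choose a deep leaf $\lambda$ with probability proportional to its size. By averaging, we may fix the algorithm's random bits so that it minimizes the instance marked at $\lambda$ with probability at least $2/3$.

By Lemma~\ref{lem:family}, a successful run reaches $\lambda$, and until then it coincides with the run on the unmarked instance. So the unmarked run misses $\lambda$ with probability at most $1/3$. By Lemma~\ref{lem:mask}, the simulated run with a random supply misses $\lambda$ with probability at most $0.4$. From now on we consider the simulated run, which is independent of the choice of $\lambda$.

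Let $\mathcal N$ be the set of internal nodes of depth less than $\Delta$. Then $\sum_{v\in\mathcal N}w_v\le n\Delta$. Each deep leaf has $\Delta$ ancestors in $\mathcal N$, and it is reached only if all their games are won. Therefore
\[
\sum_{v\in\mathcal N}w_v\Pr[\text{the game at $v$ is won}]\ \ge\ \Delta\sum_{\lambda'\text{ deep}}w_{\lambda'}\Pr[\lambda'\text{ is reached}]\ \ge\ 0.6\cdot0.9\,n\Delta .
\]

Fix $v\in\mathcal N$. Condition on the supply and on the lists at all nodes outside the subtree rooted at $v$. Then $W_v$ is determined and the list at $v$ is uniform. No proper descendant of $v$ is visited before the game at $v$ is won. So, up to that time, the algorithm and the simulator together form a deterministic player for this game. By Lemmas~\ref{lem:randgame} and~\ref{lem:charge}, the expected number of queries that stop at $v$ is at least $\frac{\delta w_v}{4}\big(\Pr[\text{the game at $v$ is won}]-0.1\big)$. Summing over $\mathcal N$ gives
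\[
q+1\ \ge\ \frac\delta4\,(0.54-0.1)\,n\Delta=\Omega\!\left(n\log n\cdot\frac{\log\log n}{\log\log\log n}\right).\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{lem:randgame}. We start with a version that has independent keys and no tests. It is an analogue of the randomized lower bound of \cite{AAD+19}.

\begin{lemma}\label{lem:pure}
Let $k$ be sufficiently large, and let $h_1,\dots,h_{2k}$ be independent uniform elements of a finite set $U$. A deterministic player who makes at most $\frac k{200}\log\log k$ probes succeeds in probing a set that violates no key with probability at most $10^{-3}$.
\end{lemma}

\begin{proof}
Write the outcome $\infty$ as $2k+1$. The \emph{frontier} $\varphi$ is the largest outcome so far, and is initially $1$. A probe \emph{advances} if its outcome exceeds the frontier. Give each integer $e$ the cost $\kappa(e):=1+2\log(|e|+2)$. Then $\sum_{e\in\mathbb Z}2^{-\kappa(e)}<1$, $\kappa(0)=3$, and $\kappa(e)\le5e$ for $e\ge1$.

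For each integer $j$ with $8\le j\le\log\log k$, let $a=a_j:=2^{2^j}$. Cut an initial part of the list into $\lfloor k/a\rfloor$ \emph{windows} of $2a$ consecutive keys. The \emph{record} of a window $h_{s+1},\dots,h_{s+2a}$ has one entry for each probe that is made while $\varphi\le s+2a$ and has outcome $o>s$. This entry is
\[
\min(o,s+2a+1)-\max(\varphi,s+1).
\]
The record is \emph{complete} once some outcome exceeds $s+2a$. The window is \emph{cheap} if its record becomes complete with total cost at most $\frac a4\log a$.

\medskip\noindent\textbf{Step 1: a window is cheap with probability at most $9/\sqrt a$.}
Condition on $h_1,\dots,h_s$. Consider the probes with outcome greater than $s+a$, up to and including the one that completes the record. Let $Z^0$ be the set of elements of $U$ in none of these probes, let $Z^1$ be the set of elements in all of them, and let $Z:=Z^0\cup Z^1$. If the record is never completed, let all three sets be empty.

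From a record we can replay the run and recover all probes and their outcomes, truncated at $s+2a+1$. So the complete records form a prefix-free family, and $\sum 2^{-\mathrm{cost}}\le1$ over this family. In particular, at most $a^{a/4}$ of them are cheap. Each complete record determines $Z$, and it can occur only if $h_{s+1},\dots,h_{s+a}\in Z$. Hence
\[
\Pr\big[\text{the window is cheap and }|Z|\le|U|/\sqrt a\big]\le a^{a/4}\cdot a^{-a/2}\le1/\sqrt a .
\]
By Markov's inequality, it now suffices to show that $\E|Z|\le8|U|/a$.

For $s+a\le t\le s+2a$, let $\tau_t$ be the first probe with outcome greater than $t$. Let $Z^0_t$ be the set of elements in none of the probes, up to and including $\tau_t$, that have outcome greater than $s+a$. If $\tau_t$ does not exist, let $Z^0_t:=\emptyset$. The set $Z^0_t$ is determined by $h_1,\dots,h_t$, it shrinks as $t$ grows, and $Z^0_{s+2a}=Z^0$. Put $\zeta_t:=|Z^0_t|/|U|$.

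Let $t<s+2a$ be even, so that a set must contain $h_{t+1}$ in order not to violate it, and fix $h_1,\dots,h_t$. Consider the hypothetical run in which every probe that violates none of these keys is answered $t+1$. Order $Z^0_t$ by the time at which an element first appears in such a probe. Break ties arbitrarily, and put elements that never appear last.

Suppose $h_{t+1}$ is the $i$-th element in this order. The real run follows the hypothetical one until such a probe contains $h_{t+1}$, and that probe is $\tau_{t+1}$. By then, the first $i$ elements have all appeared. If there is no such probe, then $Z^0_{t+1}=\emptyset$. In both cases $|Z^0_{t+1}|\le|Z^0_t|-i$. Since $h_{t+1}$ is uniform,
\[
\E[\zeta_{t+1}\mid h_1,\dots,h_t]\le\zeta_t-\zeta_t^2/2,\qquad\text{and so}\qquad\E\zeta_{t+1}\le\E\zeta_t-(\E\zeta_t)^2/2 .
\]
Thus $1/\E\zeta_t$ grows by at least $1/2$ at each of the $a/2$ even values of $t$, unless the expectation has already reached zero. This gives $\E|Z^0|\le4|U|/a$. The same argument with odd $t$ and complemented probes gives $\E|Z^1|\le4|U|/a$.

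\medskip\noindent\textbf{Step 2: summing over scales.}
By Step 1 and Markov's inequality, with probability at least $1-\sum_{j\ge8}18/\sqrt{a_j}\ge1-10^{-3}$, at most half of the windows are cheap at every scale $j$. Suppose this holds and the player succeeds using $N$ probes. Then all records are complete.

Within one record, the entries of the advancing probes are nonnegative and sum to $2a$, and at most one of them is zero. Their total cost is therefore at most $10a+3$. Since $\log a\ge256$, the other entries of a window that is not cheap cost at least $\frac a5\log a$ in total. At each scale there are at least $k/(4a)$ such windows.

A non-advancing probe has a \emph{lag} $\ell:=\varphi-o\ge0$. At each scale it appears in at most one record, with cost $\kappa(\ell)$, and only if $\ell<2a$. Dividing by $\log a_j=2^j$, we obtain for every $j$ that
\[
\sum_{\text{non-advancing probes with }\ell<2a_j}\frac{\kappa(\ell)}{2^j}\ \ge\ \frac k{20}.
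\]
Now sum over $j$. Fix a probe, and let $j_0$ be the first scale with $\ell<2a_{j_0}$. Then $\kappa(\ell)\le5+2\cdot2^{j_0}\le3\cdot2^{j_0}$, so the probe contributes at most $6$ over all scales. Hence $6N\ge\frac k{20}(\log\log k-8)$, which gives $N>\frac k{200}\log\log k$ for large $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:randgame}]
We may assume that the player stops after at most $\delta w$ moves. Put
\[
k:=\lfloor w^{1/4}\rfloor,\qquad N:=\Big\lfloor\frac k{200}\log\log k\Big\rfloor,\qquad J:=\Big\lfloor\frac{m-1}{2k}\Big\rfloor\ge\frac m{3k}.
\]
Divide the list into consecutive \emph{chunks} $1,\dots,J$ of $2k$ pairs $(h_{2i-1},h_{2i})$ each, followed by a chunk $J+1$ that holds the rest, including the guards. Chunk $i$ is \emph{entered} by the first probe that violates no key of the earlier chunks.

\medskip\noindent\textbf{Tests rarely look ahead.}
Call a test \emph{premature} if it finds a key in a chunk that has not been entered. Condition on the history before a test and on the keys of the entered chunks. The other undiscovered keys are then placed uniformly among the untested elements not used by the entered chunks. There are at least $w/2$ such elements. So a test is premature with probability at most $4m/w$, and it finds a guard prematurely with probability at most $4/w$.

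It follows that the game is won without entering chunk $J+1$ with probability at most $4\delta$. Call a chunk $i\le J$ \emph{stale} if more than $k$ of its keys are found prematurely. The expected number of stale chunks is at most $4\delta m/k\le12\delta J$. So there are at least $J/4$ of them with probability at most $48\delta$.

\medskip\noindent\textbf{Chunks are rarely crossed quickly.}
Suppose chunks $i$ and $i+1$ are both entered. Let $M_i$ be the number of moves from the probe entering chunk $i$ to the probe entering chunk $i+1$, inclusive. Call chunk $i$ \emph{fast} if it is not stale, $M_i$ is defined, and $M_i\le N$. We claim that each chunk is fast with probability at most $0.01$.

Consider the moment when the probe entering a non-stale chunk $i$ has been chosen but not answered. Select the first $k$ pairs of this chunk that contain no discovered key, and condition on the history and on all other keys. The $2k$ selected keys are uniformly random distinct elements of a known set $U$ with $|U|\ge w/2$.

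From the next $N$ moves we build a player for Lemma~\ref{lem:pure} on the selected keys, using at most one probe per move. A probe of the original player is answered by probing the same set and combining the outcome with the known keys. A test of $u\notin U$ is answered from the known keys. For a test of $u\in U$, let $\varphi$ be the current frontier among the selected keys, and let $S_0$ be an earlier probe with outcome $\varphi$. Probe the set obtained from $S_0$ by flipping $u$.
\begin{itemize}
\item If the outcome is $j<\varphi$, report that $u$ is the $j$-th selected key.
\item If the outcome exceeds $\varphi$, report that $u$ is the $\varphi$-th selected key.
\item If the outcome equals $\varphi$, report $0$.
\end{itemize}
When the keys are distinct, the report is correct unless $u$ is a selected key beyond the frontier.

Now let the selected keys be independent and uniform in $U$. Keys beyond the frontier are independent of the outcomes seen so far. So the probability that some test hits such a key is at most $2kN/|U|=o(1)$. The keys are distinct with probability $1-O(k^2/w)=1-o(1)$, and conditioning on this event restores the true distribution. If no report is wrong and the chunk is fast, then the new player succeeds within $N$ probes. By Lemma~\ref{lem:pure}, the chunk is fast with probability at most $(10^{-3}+o(1))/(1-o(1))\le0.01$, as claimed.

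\medskip\noindent\textbf{Conclusion.}
By Markov's inequality, there are at least $J/4$ fast chunks with probability at most $0.04$. So, except with probability $4\delta+48\delta+0.04<0.1$, a winning player enters chunk $J+1$ and has $M_i>N$ for at least $J/2$ chunks. The number of moves is then at least
\[
\sum_{i\le J}(M_i-1)\ \ge\ \frac{JN}2\ \ge\ \frac{m\log\log k}{1500}\ \ge\ \frac w{1500}\cdot\frac{\log\log n-4}{\log\log n}\ >\ \delta w ,
\]
which is impossible.
\end{proof}

\appendix

\section{Proof of Properties of the Main Building Block}\label{app:block}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
The function $S\mapsto F(W\setminus S)$ has the same form as $F$, with the roles of $R$ and $L$, and of odd and even indices, exchanged. Nothing below depends on which type of key comes first in the list. So every statement proved for $R$ has a counterpart for $L$, which we use without further comment.

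\medskip\noindent\textbf{Part 1.}
If $X\subsetneq R$, then $t(X)$ is odd and $F(X)=g_R(X)$ by definition. Also $F(R)=f_B(\emptyset)=0=f_R(R^\circ)=g_R(R)$. This proves Part 1, and it shows that $F(\emptyset)=F(W)=0$.

\medskip\noindent\textbf{The functions $g_D$.}
An element $j\ne h_D$ has marginal $1$ when $h_D$ is absent and marginal at most $1$ when $h_D$ is present. This gives \eqref{eq:square} for pairs that include $h_D$. For other pairs, \eqref{eq:square} holds because $|X|$ and $f_D$ are submodular. The marginal of $h_D$ is $f_D(X)-|X|\in[-2m,0]$. So $g_D$ is submodular, its marginals lie in $[-n,n]$, and $g_D(D)=0$.

\medskip\noindent\textbf{The functions $P_t$.}
Write $D=D_t$. For $j\notin X$ we have
\begin{equation}\label{eq:marg}
\partial_jP_t(X)\ \ge\ \begin{cases}a_{t,j}&\text{if }j\notin D,\\ -n&\text{if }j\in D,\end{cases}
\qquad\text{with equality if }X\not\subseteq D .
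\end{equation}
The only case that needs checking is $X\subseteq D$ and $j\notin D$. There the marginal is $a_{t,j}+n|D\setminus X|-g_D(X)$, and $g_D(X)\le g_D(D)+n|D\setminus X|=n|D\setminus X|$.

Consequently $P_t$ is submodular. Indeed, if $X+i+j\subseteq D$, then \eqref{eq:square} holds because it holds for $g_D$. Otherwise we may assume by symmetry that $X+i\not\subseteq D$, and then $\partial_jP_t(X+i)$ equals the lower bound in \eqref{eq:marg}.

\medskip\noindent\textbf{Separation of scales.}
For $0\le t\le2m$, put $s_t:=\Gamma^{(2m-t)n}$. Every scale $\sigma_{t',u}$ with $t'>t$ is at most $s_t$. Therefore
\begin{equation}\label{eq:scale}
|F(S)|\le3n^2s_t\quad\text{if }t(S)>t,
\qquad\text{while}\qquad
a_{t,u}\ge\Gamma s_t\ge10n^2s_t\quad\text{for }t\ge1 .
\end{equation}
Taking $t=0$ shows that all marginals of $F$ are at most $6n^2\Gamma^{2mn}$ in absolute value. It remains to prove that $F$ is submodular.

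\medskip\noindent\textbf{Marginals of keys.}
We claim that
\begin{equation}\label{eq:keymarg}
\partial_jF(T)\le-n\qquad\text{whenever }T\not\subseteq R\text{ and }j\in R\setminus T .
\end{equation}
Let $t=t(T)$, which is finite because $T$ violates $j$. If $h_t=j$, then $F(T)\ge10n^2s_t$ and $F(T+j)\le3n^2s_t$ by \eqref{eq:scale}, which gives the claim. Otherwise $t(T+j)=t$. For odd $t$, the marginal equals $-n$ by \eqref{eq:marg}. For even $t$, we have $j\notin D_t$, so the marginal is $-\partial_jP_t\big(W\setminus(T+j)\big)\le-a_{t,j}\le-n$.

\medskip\noindent\textbf{Submodularity.}
Fix $S$ and distinct $i,j\notin S$. Let $t$ be the least value of $t(\cdot)$ on the four sets $S$, $S+i$, $S+j$ and $S+i+j$.

\smallskip\noindent\textbf{Case 1: $t=\infty$.}
Then $i,j\in B$, and \eqref{eq:square} follows from the submodularity of $f_B$.

\smallskip\noindent\textbf{Case 2: $t<\infty$ and $h_t\notin\{i,j\}$.}
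All four sets have $h_t$ as their first violated key, so \eqref{eq:square} follows from the submodularity of $P_t$.

\smallskip\noindent\textbf{Case 3: $t<\infty$ and $h_t\in\{i,j\}$.}
By symmetry, assume that $h_t=i$ and that $t$ is odd. Then $t(S)=t(S+j)=t$, while $t(S+i)>t$ and $t(S+i+j)>t$. There are three subcases.
\begin{itemize}
\item If $j\notin R$, then $\partial_jF(S)\ge a_{t,j}\ge6n^2s_t\ge\partial_jF(S+i)$ by \eqref{eq:marg} and \eqref{eq:scale}.
\item If $j\in R$ and $S\not\subseteq R$, then $\partial_jF(S)=-n\ge\partial_jF(S+i)$ by \eqref{eq:marg} and \eqref{eq:keymarg}.
\item If $j\in R$ and $S\subseteq R$, then all four sets lie in $R$, where $F$ equals the submodular function $g_R$.
\end{itemize}
So \eqref{eq:square} holds in every case, which proves Part 2.
\end{proof}

\end{document}
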